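# The Bedford–Pinchuk classification for finite type, convex and B-regular domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega\subset\mathbb C^n$ be a smoothly bounded pseudoconvex domain with non-compact automorphism group. We prove that $\Omega$ is biholomorphic to a polynomial ellipsoid if it has finite type, is convex, or has Property (P). This completes the Bedford–Pinchuk classification for pseudoconvex domains of finite type in every dimension. It also proves the Greene–Krantz conjecture for convex domains and for domains with Property (P). Nothing is assumed about how orbits approach the boundary.

## 1. Introduction

Fix positive integers $m_1,\dots,m_{n-1}$ and put $\operatorname{wt}\alpha=\sum\alpha_j/(2m_j)$. A *polynomial ellipsoid* is a domain
$$\mathcal E_P=\{(z,w)\in\mathbb C^{n-1}\times\mathbb C:\ |w|^2+P(z)<1\},\qquad P(z)=\sum_{\operatorname{wt}\alpha=\operatorname{wt}\beta=1/2}a_{\alpha\beta}z^\alpha\bar z^\beta,$$
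where $P$ is real and positive off the origin. Its automorphism group is non-compact.

Fu, Isaev and Krantz [FIK] showed that such a domain need not be equivalent to a Reinhardt domain. The question behind their paper is whether polynomial ellipsoids are the *only* smoothly bounded domains with non-compact automorphism group. This is the conjectural Bedford–Pinchuk classification (see [IK]). The closely related Greene–Krantz conjecture [GK] says that orbits in a smoothly bounded pseudoconvex domain can accumulate only at boundary points of finite type.

To my knowledge, the best previous results are the following.

- Wong and Rosay proved that a strongly pseudoconvex domain with non-compact group is the ball.
- Bedford and Pinchuk obtained the classification for pseudoconvex domains of finite type with Levi corank at most one [BP1], for convex domains of finite type [BP2], and for real-analytic domains in $\mathbb C^2$ [BP3].
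- Zimmer obtained it for smooth convex domains whose orbits accumulate on two different closed complex faces [Z1].
- Using a theorem of S.-Y. Kim on hyperbolic automorphisms, Zimmer showed that a pseudoconvex domain of finite type with two orbit accumulation points has a weighted homogeneous model [Z2]. The case of a single accumulation point was left open, even for real-analytic boundaries.
- The Greene–Krantz conjecture has been treated for exponentially flat points and for convex domains in $\mathbb C^2$ [KK, Kr], for hyperbolic accumulation points [Ki], and for uniformly non-tangential approach in convex domains [Z1].

**Theorem.** *Let $\Omega\subset\mathbb C^n$, $n\ge2$, be a bounded pseudoconvex domain with $C^\infty$ boundary. Assume:*

**(R)** *the Bergman projection preserves $C^\infty(\overline\Omega)$;*

**(H)** *$\Omega$ has a smooth defining function $\delta$ such that the functions $(\partial\delta/\partial z_j)\circ\psi$ are holomorphic for every holomorphic disc $\psi$ in $\partial\Omega$.*

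*If $\operatorname{Aut}(\Omega)$ is non-compact, then $\Omega$ is biholomorphic to a polynomial ellipsoid with $P$ plurisubharmonic. The biholomorphism extends to a diffeomorphism of the closures. In particular, every point of $\partial\Omega$ has finite type.*

**Corollary.** *The conclusion holds for every smoothly bounded pseudoconvex domain with non-compact automorphism group in each of these classes:*

1. *domains of finite type, including all those with real-analytic boundary;*
2. *domains with Catlin's Property (P), that is, B-regular domains;*
3. *domains with a defining function that is plurisubharmonic on the boundary, including all convex domains.*

*Thus a domain in class 2 or 3 with even one point of infinite type has compact automorphism group.*

*Proof.* Condition (R) holds by [C2], [C1] and [BS] respectively. In cases 1 and 2 every disc in $\partial\Omega$ is constant, so (H) is trivial. In case 3, $\psi'$ is a null vector of the semidefinite complex Hessian of the defining function. Hence it lies in the kernel of that Hessian, which is (H). ∎

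The two conjectures are not settled here for domains that fail (R) or (H).

**Plan.** Section 3 constructs a parabolic vector field, without needing any rescaled domains to converge. Section 4 shows that it has a double zero at an orbit accumulation point. Section 5 produces a second parabolic field by sliding orbit points of depth $\varepsilon$ a distance $\sqrt\varepsilon$ along the boundary. Section 6 shows that the two fields generate $\mathfrak{sl}_2(\mathbb R)$ and identifies $\Omega$. The idea of constructing a one-parameter group and studying it at a boundary fixed point is due to Bedford and Pinchuk.

## 2. Preliminaries

Write $G=\operatorname{Aut}(\Omega)$, $\mathbb H$ for the upper half-plane, $\Delta$ for the unit disc, and $Jf=\det df$. Take $\delta$ as in (H), smooth on $\mathbb C^n$ and constant near infinity, with $\Omega=\{\delta>0\}$. Put $\theta_y(v)=2i\sum_j\delta_{z_j}(y)v_j$. Then
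$$|\delta(y+v)-\delta(y)-\operatorname{Im}\theta_y(v)|\le C_0|v|^2. \tag{1}$$
*Adapted coordinates* at $p\in\partial\Omega$ are affine coordinates $(Z,W)\in\mathbb C^{n-1}\times\mathbb C$ centred at $p$, with $W=\theta_p(y-p)$. Convergence of maps is locally uniform unless stated otherwise.

We use three standard facts.

**(F1)** By [DF1], some plurisuperharmonic function on $\Omega$ is comparable to $\delta^\eta$, where $0<\eta<1$. Hence a limit of holomorphic maps from a connected manifold to $\Omega$ has image in $\Omega$ or in $\partial\Omega$. Also, by the Hopf lemma, $\delta(f(\zeta))\ge c_z(1-|\zeta|)^{1/\eta}$ for all holomorphic $f:\Delta\to\Omega$ with $f(0)=z$.

**(F2)** (H. Cartan.) $G$ is a Lie group acting properly, and its Lie algebra $\mathfrak g$ consists of the $\mathbb R$-complete holomorphic vector fields. Isotropy groups are compact and locally linearizable. A divergent sequence in $G$ has a subsequence converging to a map $\Omega\to\partial\Omega$.

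**(F3)** Biholomorphisms between smoothly bounded domains satisfying (R) extend to diffeomorphisms of the closures. The Bergman kernel $K$ is continuous on $\overline\Omega\times\Omega$, and $K(y,\cdot)\not\equiv0$ for each $y\in\overline\Omega$ [BL]. Moreover $|K(y,z)|\le C\delta(z)^{-N}$, because $K(\cdot,z)$ is the projection of a radial bump function centred at $z$.

**Lemma 1.** *Every $X\in\mathfrak g$ is smooth on $\overline\Omega$.*

*Proof.* Let $h_t$ be its flow. The functions $t\mapsto\|h_t-f\|_{C^k(\overline\Omega)}$ are lower semicontinuous. So $t\mapsto h_t$ is a Borel homomorphism into the Polish group $\operatorname{Diff}(\overline\Omega)$, and is therefore continuous. Let $\chi\ge0$ be a bump function of integral one concentrated near $0$, and put $F=\int\chi(t)h_t\,dt$. Then $dF$ is invertible on $\overline\Omega$, and $dF\cdot X=-\int\chi'(t)h_t\,dt$ is smooth. ∎

We extend such fields smoothly to $\mathbb C^n$. Let $h_\tau=h^X_\tau$ denote the complex flow, and put
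$$\nu_X=\theta(X)=2iX\delta .$$
Then $\delta(h_\tau y)=\delta(y)+\operatorname{Im}(\tau\nu_X(y))+O(|\tau|^2)$, so $\nu_X$ is real on $\partial\Omega$. If $\nu_X=0$ on $\partial\Omega$, then $iX$ is also complete, and $X=0$ by Liouville's theorem. Define the $\operatorname{Ad}G$-invariant cone
$$\mathcal C=\{X\in\mathfrak g:\ \nu_X\ge0\text{ on }\partial\Omega\}.$$
A field $X\in\mathfrak g$ lies in $\mathcal C$ exactly when $h_\tau$ maps $\Omega$ into itself for all $\tau\in\overline{\mathbb H}$. These maps are injective and smooth on $\overline\Omega$.

For $X\in\mathfrak g$, the complex flow through $y$ exists in $\Omega$ on a maximal strip $-U_X(y)<\operatorname{Im}\tau<U_{-X}(y)$. This defines the *height function* $U_X:\Omega\to(0,\infty]$. It has the following properties.

- $U_X\circ h_\tau=U_X+\operatorname{Im}\tau$.
- If $X\in\mathcal C$, then $h_{is}(\Omega)=\{U_X>s\}$ for $s\ge0$.
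- If $g\in G$ and $g_*X=\lambda X$ with $\lambda>0$, then $U_X\circ g=\lambda U_X$.

**Lemma 2** (Forstnerič [F]). *Unless $U_X\equiv\infty$, it is plurisuperharmonic, and $2iXU_X=1$ in the sense of distributions.*

*Proof.* The function $U_X$ is lower semicontinuous. Let $\varphi$ be a closed analytic disc in $\Omega$, and let $f$ be a polynomial with $0<\operatorname{Im}f<U_X\circ\varphi$ on $\partial\Delta$. For $0\le s\le1$, the boundaries of the discs $\zeta\mapsto h_{-sf(\zeta)}\varphi(\zeta)$ stay in a compact subset of $\Omega$. By pseudoconvexity so do the discs, as long as they are defined. Hence they are defined up to $s=1$, and $U_X(\varphi(0))>\operatorname{Im}f(0)$. This proves the first assertion. The second follows from the first property above. ∎

**Lemma 3.** *Let $u\ge0$ be superharmonic on $\{\operatorname{Im}w>a\}$. Suppose $u(w)\ge(\kappa-o(1))\operatorname{Im}w$ as $w\to\infty$ in every closed sector of $\mathbb H$. Then $u(w)\ge\kappa(\operatorname{Im}w-a)$.*

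*Proof.* Bound $u$ below by its Poisson integral over the arc of a half-disc of radius $R$, and let $R\to\infty$. ∎

We say that $Y$ has a *double zero* at $p$ if $Y=O(|y-p|^2)$. The next lemma is a rigidity statement of Burns–Krantz type [BK].

**Lemma 4.** *Let $0\ne Y\in\mathfrak g$ have a double zero at $p\in\partial\Omega$. In adapted coordinates, both its $W$-component $Y^W$ and $\nu_Y$ equal $cW^2+O(|y|^3)$, with $c\in\mathbb R\setminus\{0\}$. Hence any two elements of $\mathfrak g$ with a double zero at $p$ are linearly dependent.*

*Proof.* The two functions have the same quadratic part. It is a holomorphic polynomial that is real on $\{\operatorname{Im}W=0\}$, so it equals $cW^2$ with $c$ real.

By Liouville's theorem, one of $U_{\pm Y}$ is not identically infinite. Changing the sign of $Y$, suppose it is $U=U_Y$. Choose the $W$-axis and a small $r>0$ so that $U(0,ir)<\infty$ and so that $\Omega$ contains the discs $\{Z\}\times\{|W-ir|<r-C|Z|^2\}$ for small $Z$.

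Fix $M$. By the mean value inequality, the integral of $U(Z,\cdot)$ over the annulus $r-Ms\le|W-ir|<r-C|Z|^2$ is at most $2\pi rMs\,U(Z,ir)$. The mean of $U(Z,ir)$ over $|Z|\le Ms$ is at most $U(0,ir)$. Therefore the functions $y\mapsto sU(sy)$ are bounded in $L^1_{\rm loc}(\mathbb C^{n-1}\times\mathbb H)$ as $s\to0$.

A subsequence converges in $L^1_{\rm loc}$ to a non-negative plurisuperharmonic function $U_0$. It is independent of $Z$ by Liouville's theorem. Passing to the limit in $2iYU=1$ gives $2icW^2\partial_WU_0=1$. So $c\neq0$. ∎

## 3. A parabolic vector field

Call $X\in\mathcal C\setminus\{0\}$ *parabolic* if for each $z\in\Omega$ there are $c,N>0$ such that
$$|Jh_\tau(z)|\ge c(1+|\tau|)^{-N}\qquad(\tau\in\overline{\mathbb H}). \tag{2}$$
The set $\mathcal P$ of parabolic fields is invariant under positive scaling. By (F3), it is also invariant under $\operatorname{Ad}G$.

**Lemma 5.** *(a) A parabolic field $X$ has no zeros in $\Omega$, and $U_X$ is finite.*

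*(b) If $X,Y\in\mathcal P$ commute, then $X+Y\in\mathcal P$.*

*Proof.* (a) At a zero, $X$ is linearizable with eigenvalues $i\lambda_j$, where the $\lambda_j$ are real and not all zero. Cauchy estimates for $h_{is}$ give $\lambda_j\ge0$. Then $Jh_{is}$ decays exponentially there, contrary to (2). If $U_X(z)=\infty$, then $X(z)=0$ by Liouville's theorem.

(b) Fix $z$. Put $g_\tau=h^X_{\tau_1}h^Y_{\tau_2}$ and $F(\tau)=C-\log|Jg_\tau(z)|$. For large $C$, the function $F$ is non-negative and continuous on $\overline{\mathbb H}^2$, and pluriharmonic inside. By (2) it grows at most logarithmically in each variable separately. So it is the iterated Poisson integral of its values on $\mathbb R^2$.

The map $\tau\mapsto g_\tau(z)\in\Omega$ is holomorphic on $\{\operatorname{Im}\tau_j>-\epsilon\}$ for some $\epsilon>0$. Thus (F1) gives $\delta(g_tz)\ge c(1+|t|)^{-N}$ for $t\in\mathbb R^2$. Cauchy estimates for $g_t^{-1}$ give $|Jg_t(z)|\ge c\,\delta(g_tz)^n$. Hence $F=O(\log(2+|\tau|))$ on $\mathbb R^2$, and so on $\overline{\mathbb H}^2$. Restrict to $\tau_1=\tau_2$. Finally $X+Y\ne0$, since $\nu_X$ and $\nu_Y$ are non-negative and not identically zero on $\partial\Omega$. ∎

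**Proposition 6.** *Let $g_k\in G$ converge to $g:\Omega\to\partial\Omega$, and put $\vartheta_z=\theta_{g(z)}$. After passing to a subsequence, there are $\varepsilon_k\to0$ and $X\in\mathcal P$ such that*
$$\delta\circ g_k/\varepsilon_k\to U_X, \tag{3}$$
$$F_k(z,v):=g_k^{-1}(g_k(z)+\varepsilon_kv)\to h^X_{\vartheta_z(v)}(z)\quad\text{on }\{\operatorname{Im}\vartheta_z(v)>-U_X(z)\}. \tag{4}$$

Note that multiplying all $\varepsilon_k$ by $a>0$ replaces $X$ by $aX$.

*Proof.* **The flow.** By (H), $\vartheta_z$ is holomorphic in $z$. Fix a closed ball $B\subset\Omega$ and put $\varepsilon_k=\min_B\delta\circ g_k$. By (1),
$$\delta(g_k(z)+\varepsilon_kv)=\delta(g_k(z))+\varepsilon_k(\operatorname{Im}\vartheta_z(v)+o(1)). \tag{5}$$
So $F_k$ is eventually defined on each compact subset of the connected open set
$$\{\operatorname{Im}\vartheta_z(v)>0\}\cup\{z\in\operatorname{int}B,\ \operatorname{Im}\vartheta_z(v)>-1\}.$$
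Pass to a convergent subsequence. Since $F_k(z,0)=z$, the limit takes values in $\Omega$. By Liouville's theorem it depends on $v$ only through $\tau=\vartheta_z(v)$. Write it as $h_\tau(z)$; it is holomorphic in $(\tau,z)$.

We have $g\circ h_\tau=g$ and $F_k(F_k(z,v),v')=F_k(z,v+v')$. Hence $h_{\tau'}h_\tau=h_{\tau+\tau'}$ for $\tau,\tau'\in\mathbb H$. On $\operatorname{int}B$ the family extends across real $\tau$, with $h_0=\mathrm{id}$. By Vitali's theorem and (F1), it extends continuously to a map $\overline{\mathbb H}\times\Omega\to\Omega$. So $(h_t)_{t\in\mathbb R}$ is a one-parameter subgroup of $G$. Its generator $X$ lies in $\mathcal C$ and has complex flow $h_\tau$.

**The limit of the defining function.** Let $z_k\to z\in\Omega$.

Suppose $0<\sigma<U_X(z)$, and write $z=h_{i\sigma}(z')$. Near $z'$ choose a holomorphic $v(y)$ with $\vartheta_y(v(y))=1$. The maps $F_k(y,i\sigma v(y))$ converge to the injective map $h_{i\sigma}$. So they take the value $z_k$ at points tending to $z'$. By (5), $\liminf\delta(g_kz_k)/\varepsilon_k\ge\sigma$.

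Conversely, suppose $\delta(g_kz_k)\ge\sigma\varepsilon_k$ along a subsequence, with $\sigma>0$. Take $v$ with $\vartheta_z(v)=1$. A limit of the maps $\tau\mapsto F_k(z_k,\tau v)$ continues the flow line through $z$ to $\operatorname{Im}\tau>-\sigma$. So $U_X(z)\ge\sigma$.

Thus $\delta(g_kz_k)/\varepsilon_k\to U_X(z)$. This proves (3), with $U_X$ continuous and for now valued in $(0,\infty]$. Then (4) follows from (5) and Vitali's theorem. Since $\min_BU_X=1$, we have $X\ne0$.

**Parabolicity.** For $\gamma\in G$ the Bergman kernel satisfies
$$J\gamma(z)K(\gamma z,z')=K(z,\gamma^{-1}z')\overline{J\gamma^{-1}(z')}.$$
By (F3), $\max_{z'\in B}|K(y,z')|$ is bounded below for $y\in\overline\Omega$. Hence $|J\gamma(z)|\le C\delta(z)^{-N}\max_B|J\gamma^{-1}|$. Applying this also to $\gamma^{-1}$ gives
$$|J\gamma(z)|\le C\delta(z)^{-N}\max_B|J\gamma|.$$
So a subsequence of $Jg_k/\max_B|Jg_k|$ converges to a holomorphic function $\phi$ with $|\phi|\le C\delta^{-N}$. It has no zeros, by Hurwitz's theorem.

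Take a local holomorphic $v(y)$ with $\vartheta_y(v(y))=1$, and put $f_k(y)=F_k(y,\tau v(y))$. Differentiating $g_k\circ f_k=g_k+\varepsilon_k\tau v$ gives
$$(Jg_k\circ f_k)\,Jf_k=Jg_k\cdot\det\big(I+\tau\varepsilon_k(dg_k)^{-1}dv\big).$$
By (4), $\varepsilon_k(dg_k)^{-1}\to X\otimes\vartheta$. So the determinant tends to $1+\tau\vartheta(dv\cdot X)$. This equals $1$, because $\vartheta(v)=1$ and $\vartheta$ is constant along the flow. Hence $Jh_\tau=\phi/(\phi\circ h_\tau)$. By (F1), $\delta(h_\tau z)$ is bounded below by a constant times a negative power of $1+|\tau|$. This gives (2). ∎

## 4. The boundary fixed point

**Proposition 7.** *For each $X\in\mathcal P$ there is $p\in\partial\Omega$ such that:*

*(a) every holomorphic disc in $\partial\Omega$ through $p$ is constant;*

*(b) every $Y\in\mathcal C$ with $U_Y\ge U_X$, in particular $X$, has a double zero at $p$;*

*(c) $h_t^X\to p$ on $\Omega$ as $t\to+\infty$.*

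*Proof.* Write $U=U_X$ and $\nu=\nu_X$. Fix $z_0\in\Omega$ and put $\Gamma(w)=h_w(z_0)$. Since $X(\Gamma(w))=\Gamma'(w)=O(1/\operatorname{Im}w)$ and $X$ has no zeros in $\Omega$, the point $\Gamma(w)$ approaches $\partial\Omega$ as $\operatorname{Im}w\to\infty$.

**Step 1: $\varrho(s):=\delta(\Gamma(is))\ge c_0/s$ for large $s$.**

Write a point of $\Omega$ near the boundary as $y=x+i\sigma T$, where $x\in\partial\Omega$ and $iT$ is the inner unit normal at $x$. Then $\nu(x)\ge0$, and $d\nu_x(T)$ is real because $T$ is tangent. Since $d\nu(iT)=i\,d\nu(T)-2i\,\bar\partial\nu(T)$, we get
$$\operatorname{Re}\nu(y)\ge-C\delta(y)|\bar\partial\nu(y)|-C\delta(y)^2 .$$
Here $\bar\partial\nu=2i\sum\delta_{z_j\bar z_l}X_j\,d\bar z_l$.

Every limit of the maps $w\mapsto\Gamma(sw)$ as $s\to\infty$ is a holomorphic map $\psi:\mathbb H\to\partial\Omega$. Along the same sequence, $sX(\Gamma(is))\to\psi'(i)$. By (H), $\sum_j\delta_{z_j\bar z_l}(\psi)\psi_j'=0$. So $|\bar\partial\nu(\Gamma(is))|=o(1/s)$.

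As $\varrho'(s)=\operatorname{Re}\nu(\Gamma(is))$, it follows that
$$(s\varrho)'\ge\varrho\,(1-o(1)-Cs\varrho).$$
For large $s$, then, $s\varrho$ increases whenever it is small. This proves Step 1.

**Step 2: $U\ge t/2$ on the ball of radius $c_1/t$ about $y_t=\Gamma(it)$, for large $t$.**

Compose the function in (F1) with $\Gamma$, and compare it with the harmonic measure of the segment $i[t,2t]$ in $\mathbb H$. By Step 1, there is an integer $N$ such that
$$\delta(\Gamma(w))\ge c\,t^{-1}(t/|w|)^N\qquad(\operatorname{Im}w\ge t/2).$$
So for $|v|\le c_1/t$ the map
$$f(w)=\Gamma(w)+(it/w)^Ne^{i(w-it)/t}\,v$$
sends $\{\operatorname{Im}w>t/2\}$ into $\Omega$.

The maps $h_w$ are uniformly bounded and satisfy (2). By the quantitative inverse function theorem, $h_w(\Omega)$ contains a ball of radius $c(1+|w|)^{-N'}$ about $\Gamma(w)$. In closed sectors $f-\Gamma$ decays exponentially. So for large $w$ in such a sector, $f(w)\in h_w(\Omega)$, and hence $U(f(w))\ge\operatorname{Im}w$. Lemma 3 gives $U(y_t+v)=U(f(it))\ge t/2$.

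**Step 3: $U$ has a pole on the boundary.**

Let $q$ be a limit point of $y_t$, and work along a sequence with $y_t\to q$. Fix $v_0$ with $\theta_q(v_0)=1$, and put $A=C_0(|v_0|+1)^2$. Suppose $\theta_{y_t}(v)=1$ and $|v-v_0|<1$. By (1) and Step 1, the map $a\mapsto y_t+av$ sends the disc
$$\{a:\ c_0/t+\operatorname{Im}a-A|a|^2>0\}$$
into $\Omega$. Let $\mathcal G_t$ be the positive Green function of this disc with pole $0$.

For small fixed $c_2>0$, the function $\mathcal G_t$ is bounded on $|a|=c_2/t$, uniformly in $t$. On that circle $U(y_t+av)\ge t/2$, by Step 2. Hence $U(y_t+av)\ge ct\,\mathcal G_t(a)$ outside the circle. As $t\to\infty$, $t\,\mathcal G_t$ converges to a positive multiple of the Poisson kernel $(\operatorname{Im}a-A|a|^2)/|a|^2$.

A fixed point $q+av$ with $\theta_q(v)=1$ and $a\ne0$ can be written as $y_t+a_tv_t$, where $\theta_{y_t}(v_t)=1$ and $(a_t,v_t)\to(a,v)$. Putting $a=-1/w$, we obtain $\kappa>0$ for which $q$ has the following property.

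> $(*)$ There are $A>0$ and $v_0$ with $\theta_q(v_0)=1$ such that $U(q-v/w)\ge\kappa(\operatorname{Im}w-A)$ whenever $\operatorname{Im}w>A$, $\theta_q(v)=1$ and $v$ is near $v_0$.

**Step 4: poles propagate along boundary discs.** This is an analogue of Siu's theorem on Lelong numbers.

Keep $\kappa$ fixed. Let $\Sigma$ be the set of $p\in\partial\Omega$ such that
$$U(p-v/w)\ge\kappa(\operatorname{Im}w-C_0|v|^2)\quad\text{whenever }\theta_p(v)=1,\ \operatorname{Im}w>C_0|v|^2. \tag{6}$$
It is closed, because for a fixed point $p-v/w$ the pair $(v,w)$ depends continuously on $p$. Its points satisfy $(*)$.

We claim that *if $\psi:\Delta\to\partial\Omega$ is holomorphic and $q=\psi(0)$ satisfies $(*)$, then $\psi(\Delta)\subset\Sigma$.*

Fix $0<|\zeta_1|<r<1$ and $v_1$ with $\theta_{\psi(\zeta_1)}(v_1)=1$. By (H), $\theta_\psi$ is a nowhere vanishing holomorphic covector. So there is a holomorphic $V:\Delta\to\mathbb C^n$ with $\theta_\psi(V)=1$, $V(0)=v_0$ and $V(\zeta_1)=v_1$. Let $A'=C_0\max_{|\zeta|\le r}|V|^2$.

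Given $w_1$ with $\operatorname{Im}w_1>A'$, put $\zeta(w)=\zeta_1e^{i\epsilon(w-w_1)}$, with $\epsilon>0$ so small that $|\zeta|<r$ on $\mathbb H$. By (1),
$$f(w)=\psi(\zeta(w))-V(\zeta(w))/w$$
maps $\{\operatorname{Im}w>A'\}$ into $\Omega$. In closed sectors, $f(w)$ is exponentially close to $q-v_0/w$. So $(*)$ gives $U(f(w))\ge(\kappa-o(1))\operatorname{Im}w$ there. By Lemma 3,
$$U(\psi(\zeta_1)-v_1/w_1)\ge\kappa(\operatorname{Im}w_1-A').$$
This holds for all such $w_1$. A second use of Lemma 3, in the variable $w_1$, replaces $A'$ by $C_0|v_1|^2$. So $\psi(\zeta_1)\in\Sigma$, and $\psi(0)\in\Sigma$ since $\Sigma$ is closed. This proves the claim.

By Step 3 and the claim for a constant disc, $\Sigma\neq\emptyset$. Let $p$ be a point of $\Sigma$ farthest from the origin. Every boundary disc through $p$ lies in $\Sigma$, so it is constant by the maximum principle. This proves (a).

**Step 5: proof of (b).**

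Let $U_Y\ge U$. By (a) and (F1), the discs $\zeta\mapsto h^Y_{\zeta U(y)}(y)$, $\zeta\in\Delta$, converge to the constant $p$ as $y\to p$. Hence $U(y)Y(y)\to0$.

Use adapted coordinates at $p$. For small fixed $Z$ and small $s>0$, (6) gives $U(\sqrt sZ,is)\ge\kappa/(2s)$. Thus $Y(\sqrt sZ,is)=o(s)$. Let $Q(Z)$ be the quadratic part of $Y$ in $Z$. Taylor expansion gives
$$Y(0)=0,\qquad\partial_ZY(0)=0,\qquad i\,\partial_WY(0)+Q(Z)=0$$
for all small $Z$. So $dY(0)=0$, which proves (b). We also obtain $Q=0$.

**Step 6: proof of (c).**

By Step 5 and Lemma 4, after multiplying $X$ by a positive constant,
$$X=W^2\partial_W+W(BZ+Wb)\cdot\partial_Z+O(|y|^3)$$
for a matrix $B$ and a vector $b$. In the variables $w=-1/W$ and $\zeta=Z/W$, the real flow is
$$\dot w=1+O\Big(\frac{(1+|\zeta|)^3}{|w|}\Big),\qquad \dot\zeta=\frac{(I-B)\zeta-b}{w}+O\Big(\frac{(1+|\zeta|)^4}{|w|^2}\Big).$$
Put $\tau=t+iR$, with $R$ large. Consider the convex set of continuous paths on $t\ge0$ with $|w-\tau|\le|\tau|^{1/2}$ and $|\zeta|\le|\tau|^{1/10}$. Along such a path the system reads
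$$\dot w=1+e_1,\qquad\dot\zeta=(I-B)\zeta/\tau+e_2,\qquad |e_1|\le C|\tau|^{-7/10},\quad|e_2|\le C|\tau|^{-1}.$$

Regard $e_1,e_2$ as given and solve these linear equations. For the first, take $w(0)=iR$. For the second, use variation of constants. Integrate from $0$ on the generalized eigenspaces of $I-B$ whose eigenvalues have real part $\le0$, and from $\infty$ on the others. The resulting path satisfies $|w-\tau|\le C|\tau|^{3/10}$ and $|\zeta|\le C(\log|\tau|)^n$.

For large $R$ this defines a self-map of the set of paths. It is continuous for locally uniform convergence and has relatively compact image. The Schauder–Tychonoff theorem gives a fixed point, which is a trajectory tending to $p$. It starts at a point with $W=i/R$ and $|Z|\le R^{-9/10}$, which lies in $\Omega$ by (1).

So every limit of $h_t$ as $t\to+\infty$ maps $\Omega$ into $\partial\Omega$ and takes the value $p$. By (a), it is constant. ∎

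## 5. A second parabolic field

Fix $p\in\partial\Omega$ and $T$ with $\theta_p(T)=1$. Near $p$, put $\alpha(y)=\arg\theta_y(T)$, with $\alpha(p)=0$. Choose $\beta\in\mathbb R$ so that $\delta(p+(a+i\beta a^2)T)=O(a^3)$ for real $a$. As $y\to p$, $L\to0$ in $\mathbb C$, and $a\to0$ in $\mathbb R$, Taylor's formula gives
$$\delta\big(y+(ae^{-L}+i\beta a^2)T\big)=\delta(y)+a|e^{-L}\theta_y(T)|\sin(\alpha(y)-\operatorname{Im}L)+o(a^2). \tag{7}$$
Pseudoconvexity lets us remove the middle term along an orbit.

**Lemma 8 (sliding).** *Let $g_k\in G$ converge to the constant $p$. Suppose that $\delta\circ g_k/\varepsilon_k$ converges to a positive finite function. Then there are holomorphic functions $L_k\to0$, defined on domains exhausting $\Omega$, with*
$$\operatorname{Im}L_k=\alpha\circ g_k+o(\sqrt{\varepsilon_k}).$$
*Consequently the maps $\Phi_k^a=g_k+(ae^{-L_k}+i\beta a^2)T$ satisfy*
$$\delta\circ\Phi_k^a=\delta\circ g_k+o(\varepsilon_k), \tag{8}$$
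*uniformly on compact sets and for real $a=O(\sqrt{\varepsilon_k})$.*

*Proof.* **On discs.** Fix a compact set $S\subset\Omega$ and a closed affine disc in $S$. Let $L$ be holomorphic on the disc, with $\operatorname{Im}L=\alpha\circ g_k$ on its boundary and $\operatorname{Re}L=0$ at its centre. Since $\alpha\circ g_k\to0$ in $C^1(S)$, we have $L\to0$ uniformly over all such discs.

Fix $M$ and take $a=\pm M\sqrt{\varepsilon_k}$. By (7), for large $k$ the analytic disc $g_k+(ae^{-L}+i\beta a^2)T$ has its boundary in $\Omega$. So do its translates by $isT$ for $0\le s\le s_0$, where $s_0>0$ is small and fixed. The last translate lies entirely in $\Omega$. By the continuity principle, so does the disc itself.

Using (7) with both signs of $a$ gives $|\alpha\circ g_k-\operatorname{Im}L|\le C_S\sqrt{\varepsilon_k}/M$ for large $k$. As $M$ is arbitrary, $u_k=\alpha\circ g_k/\sqrt{\varepsilon_k}$ is within $o(1)$ of a harmonic function on each affine disc in $S$, uniformly over these discs.

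**On domains.** Let $\mathcal N$ be a small coordinate box about $p$ in which $\partial\Omega$ is a graph. Each compact subset of $\Omega$ lies in a domain
$$\Omega'=g_j^{-1}\big((\Omega+isT)\cap\mathcal N\big),$$
with $j$ large and $s>0$ small. These domains are contractible, pseudoconvex and relatively compact in $\Omega$.

Fix $\Omega'$ and a radial mollifier $\chi$ of small radius. Averaging over circles shows that $u_k-u_k*\chi\to0$ on $\Omega'$.

Let $\Delta_v$ be the Laplacian along a complex direction $v$. On each complex line parallel to $v$, the function $\Delta_v\chi$ integrates to zero against harmonic functions. The same holds with $\chi$ replaced by any of its derivatives. Hence $\Delta_v(u_k*\chi)\to0$ in $C^\infty(\Omega')$. By polarization, $dd^c(u_k*\chi)\to0$ in $C^\infty(\Omega')$.

On $\Omega'$, the operator $dd^c$ maps smooth real functions onto the Fréchet space of closed real $(1,1)$-forms. By the open mapping theorem, $u_k*\chi$ differs from a pluriharmonic function by $o(1)$. So does $u_k$.

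Multiply this pluriharmonic function by $\sqrt{\varepsilon_k}$ and write it as $\operatorname{Im}L_k$, with $\operatorname{Re}L_k=0$ at a base point. Then $L_k\to0$. A diagonal argument over $\Omega'$ completes the construction, and (8) follows from (7). ∎

**Proposition 9.** *If $G$ is non-compact, then $\mathcal P$ contains two linearly independent fields.*

*Proof.* By Proposition 6, $\mathcal P\ne\emptyset$. Suppose that $\mathcal P=\mathbb R_{>0}X$, and write $U=U_X$. Fix $z_0\in\Omega$ and put $\varepsilon(g)=\delta(gz_0)/U(z_0)$. By Proposition 6,
$$\delta\circ g/\varepsilon(g)\to U\qquad\text{as }g\to\infty\text{ in }G. \tag{9}$$

Each $g\in G$ satisfies $g_*X=\lambda X$ and $U\circ g=\lambda U$ for some $\lambda>0$. If $\lambda>1$, then $g^k\to\infty$ in $G$, and (9) gives $\delta(g^{k+1}z_0)/\delta(g^kz_0)\to\lambda$. This contradicts $\delta(g^kz_0)\to0$. The same applies to $g^{-1}$. So $G$ preserves both $X$ and $U$.

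Take $p$ from Proposition 7, and $g_k\in G$ converging to $p$. Put $\varepsilon_k=\varepsilon(g_k)$, and let $\Phi^a_k$ be given by Lemma 8. We pass to subsequences freely.

**Claim.** *Let $|a_k|\le\sqrt{\varepsilon_k}$, $\gamma_k\in G$ and $\psi_k=\gamma_k^{-1}\circ\Phi_k^{a_k}$. If $\psi_k(z_0)$ stays in a compact subset of $\Omega$, then a subsequence of $\psi_k$ converges to an automorphism.*

Let $\psi_k\to\psi:\Omega\to\Omega$. We construct an inverse by sliding back.

Since $\gamma_k(\psi_k(z_0))\to p$, Proposition 7(a) gives $\gamma_k\to p$. By (8) and (9), $\varepsilon(\gamma_k)/\varepsilon_k\to U(z_0)/U(\psi(z_0))$. So Lemma 8 applies to $\gamma_k$ with the same $\varepsilon_k$. Call the resulting functions and maps $\tilde L_k$ and $\tilde\Phi_k^a$. Then
$$\operatorname{Im}(L_k-\tilde L_k\circ\psi_k)=\alpha\circ g_k-\alpha\circ\Phi_k^{a_k}+o(\sqrt{\varepsilon_k})=O(\sqrt{\varepsilon_k}).$$
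Hence $L_k-\tilde L_k\circ\psi_k=c_k+O(\sqrt{\varepsilon_k})$ on compact sets, with real constants $c_k\to0$.

Put $b_k=-a_ke^{-c_k}$. The first-order displacements cancel, leaving
$$\tilde\Phi_k^{b_k}\circ\psi_k=g_k+\varepsilon_kf_kT,$$
where the $f_k$ are holomorphic and locally bounded. By two uses of (8), $\delta$ of the left side equals $\delta\circ g_k+o(\varepsilon_k)$. So $\operatorname{Im}f_k\to0$, and we may assume that $f_k$ tends to a real constant $t$.

By (4), $(g_k^{-1}\tilde\Phi_k^{b_k})\circ\psi_k\to h_t$. Passing to a limit of $g_k^{-1}\tilde\Phi_k^{b_k}$ and composing with $h_{-t}$, we get a holomorphic $\psi':\Omega\to\Omega$ with $\psi'\psi=\mathrm{id}$. Then $\psi\psi'$ is the identity on the open set $\psi(\Omega)$, hence everywhere. This proves the Claim.

Let $d$ be the Kobayashi distance. The function $a\mapsto d(\Phi_k^a(z_0),Gz_0)$ is continuous and vanishes at $a=0$. It tends to zero uniformly on $|a|\le\sqrt{\varepsilon_k}$. Otherwise, along a subsequence, it takes some fixed small value $r>0$ at points $a_k$. Choose $\gamma_k$ with $d(\psi_k(z_0),z_0)\le2r$. Small Kobayashi balls are relatively compact, so the Claim gives $\psi\in G$ with $d(\psi(z_0),Gz_0)=r$. This is absurd.

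Now take $a=\pm\sqrt{\varepsilon_k}$. By the Claim, we may write $\Phi_k^a=\gamma_k\circ\psi_k$, with $\psi_k$ converging to an automorphism. Absorbing that automorphism into $\gamma_k$, we arrange that $\psi_k\to\mathrm{id}$. Since $\gamma_k$ preserves $X$,
$$\nu_X\circ\Phi_k^a=2i\,(\psi_k^*X)(\delta\circ\Phi_k^a).$$
By (8) and (9), $\nu_X\circ\Phi_k^a/\varepsilon_k\to2iXU=1$ in distributions. The same holds for $a=0$. Thus
$$\varepsilon_k^{-1}\Big(\nu_X\circ\Phi_k^{\sqrt{\varepsilon_k}}+\nu_X\circ\Phi_k^{-\sqrt{\varepsilon_k}}-2\,\nu_X\circ g_k\Big)\to0$$
in distributions.

On the other hand, $\nu_X=cW^2+O(|y|^3)$ at $p$, with $c\ne0$, by Proposition 7(b) and Lemma 4. By Taylor's formula, the same expression converges locally uniformly to $2c$. This contradiction proves the proposition. ∎

## 6. Proof of the Theorem

**An $\mathfrak{sl}_2$-triple.** Take linearly independent $X,Y\in\mathcal P$, and write $h_\tau=h_\tau^X$.

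Suppose they commute. Then $X+Y\in\mathcal P$ by Lemma 5, and $U_X,U_Y\ge U_{X+Y}$. By Proposition 7(b), $X$ and $Y$ have a common double zero. This contradicts Lemma 4. So $[X,Y]\ne0$.

The field $[X,[X,Y]]$ has a double zero wherever $X$ does. By Lemma 4 it equals $aX$ for some real $a$. Hence
$$h_t^*Y=Y+t[X,Y]+\tfrac12at^2X\in\mathcal C\qquad(t\in\mathbb R).$$
Since $\nu_{[X,Y]}\not\equiv0$ on $\partial\Omega$, this forces $a>0$. In the same way, $[Y,[Y,X]]=a'Y$.

Rescale $Y$ so that $a=2$, and put $D=\frac12[X,Y]$. The Jacobi identity gives $a'=2$. Thus
$$[X,D]=X,\qquad[X,Y]=2D,\qquad[D,Y]=Y.$$
These are the relations of $\partial_w$, $w\partial_w$, $w^2\partial_w$.

**An interior base point.** Let $q$ be the point given by Proposition 7 for $Y$. Then $Y(q)=D(q)=0$. In adapted coordinates at $q$, $Y^W=cW^2+O(|y|^3)$ with $c>0$. Comparing the coefficients of $W^2\partial_W$ in $[Y,[Y,X]]=2Y$ gives $\nu_X(q)=X^W(q)=1/c>0$. So $h_w(q)\in\Omega$ for all $w\in\mathbb H$.

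We have $h_w^*D=D+wX$ and $h_w^*Y=Y+2wD+w^2X$. Hence $D=wX$ and $Y=w^2X$ at $h_w(q)$. Therefore the three fields
$$R=X+Y,\qquad E=D-iX,\qquad M=Y-2iD-X$$
vanish at $o=h_i(q)$. They satisfy $R=2iE+M$ and $[E,M]=M$.

**Coordinates at $o$.** By (F2), and since $R\in\mathcal C$, there are local coordinates at $o$ in which $R=2i\sum\lambda_jx_j\partial_{x_j}$ with $\lambda_j\ge0$. The automorphism $\iota=\exp(\pi R)$ is then $\operatorname{diag}(e^{2\pi i\lambda_j})$. It preserves $X$, $D$ and $Y$, because $\operatorname{ad}R$ has eigenvalues $0,\pm2i$ on their span.

The germ at $o$ of the time-$1/(2i)$ flow of $M$ commutes with $\iota$ and pulls $R$ back to $2iE$. After this change of coordinates,
$$E=\sum\lambda_jx_j\partial_{x_j},\qquad\iota=\operatorname{diag}(e^{2\pi i\lambda_j}).$$
Since $[E,X]=-X$ and $X(o)\neq0$, we may assume that $X(o)=\partial_{x_n}$ and $\lambda_n=1$.

Now use the chart $(z,w)\mapsto h_{w-i}(z,0)$, with $(z,w)$ in a small polydisc about $(0,i)$. In this chart,
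$$X=\partial_w,\qquad D=w\partial_w+\sum_{j<n}\lambda_jz_j\partial_{z_j},\qquad\iota(z,w)=(e^{2\pi i\lambda}z,w).$$
Here $e^{\zeta\lambda}z$ means $(e^{\zeta\lambda_j}z_j)_j$.

**The height function is a polynomial.** The trajectory $h_{-is}(o)$ first meets $\partial\Omega$ at $s=1$, at the point $q$, and it does so transversally. By the implicit function theorem, $U=U_X$ is smooth near $o$. Thus
$$U=\operatorname{Im}w-P(z)$$
in the chart, with $P$ smooth. Since $U\circ\exp(sD)=e^sU$, we have
$$P(e^{-s\lambda}z)=e^{-s}P(z)\qquad(s\ge0). \tag{10}$$

Suppose some $\lambda_j=0$. By (10), $P$ vanishes on the $z_j$-axis, so $U=1$ on the disc $\zeta\mapsto(\zeta e_j,i)$. As $s\uparrow1$, the images of this disc under $h_{-is}$ converge to a holomorphic disc in $\partial\Omega$ through $q$. The limit is injective because $X$ is smooth up to the boundary. This contradicts Proposition 7(a). So all $\lambda_j>0$.

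By (10) and Taylor's theorem, $P$ is a polynomial whose monomials $z^\alpha\bar z^\beta$ satisfy $\lambda\cdot\alpha+\lambda\cdot\beta=1$. Since $U\circ\iota=U$, they also satisfy $\lambda\cdot\alpha-\lambda\cdot\beta\in\mathbb Z$. Therefore
$$P=P_0+\operatorname{Re}Q,$$
where $Q$ is a holomorphic polynomial and every monomial of $P_0$ has $\lambda\cdot\alpha=\lambda\cdot\beta=\frac12$.

**Globalization.** The real flow of $-E$ is
$$\Psi_s=h_{i(1-e^{-s})}\circ\exp(-sD),\qquad s\ge0.$$
It maps $\Omega$ biholomorphically onto $\{U>1-e^{-s}\}$, and $U\circ\Psi_s=1+e^{-s}(U-1)$. In the chart it is the affine contraction
$$\Lambda_s(z,w)=(e^{-s\lambda}z,\ i+e^{-s}(w-i)).$$
By Vitali's theorem, $\Psi_s\to o$ on all of $\Omega$. So $F=\Lambda_s^{-1}\circ(z,w)\circ\Psi_s$, with $s$ large on each compact set, is a well-defined injective holomorphic map $\Omega\to\mathbb C^n$.

The polynomial $\rho=\operatorname{Im}w-P(z)$ satisfies $\rho\circ\Lambda_s=1+e^{-s}(\rho-1)$. Hence $\rho\circ F=U>0$. Conversely, suppose $\rho(m)>0$. For large $s$, the point $\Lambda_s(m)$ lies in the chart and has $U>1-e^{-s}$. So it equals $\Psi_s(y)$ for some $y\in\Omega$, and $F(y)=m$. Thus $F(\Omega)=\{\rho>0\}$. Replacing $w$ by $w-iQ(z)$, we obtain
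$$\Omega\cong\{\operatorname{Im}w>P_0(z)\}.$$

**The bounded model.** By Lemma 2, $P_0$ is plurisubharmonic. Since $P_0(e^{\zeta\lambda}z)=e^{\operatorname{Re}\zeta}P_0(z)$ is subharmonic in $\zeta$, we have $P_0\ge0$. If $P_0(z)=0$ for some $z\ne0$, then $\zeta\mapsto(e^{\zeta\lambda}z,i)$ gives a non-constant entire curve in $\Omega$, which is impossible. So $P_0>0$ off the origin. Restricting to the coordinate axes shows that $\lambda_j=1/(2m_j)$ with $m_j\in\mathbb N$.

The Cayley transform
$$z_j\mapsto\Big(\frac{2i}{w+i}\Big)^{1/m_j}z_j,\qquad w\mapsto\frac{w-i}{w+i}$$
maps $\{\operatorname{Im}w>P_0\}$ onto $\mathcal E_{P_0}$. This domain is bounded. Its boundary is smooth and real-analytic by Euler's identity, so it has finite type [DF2]. It satisfies (R) by [BS].

By (F3), the biholomorphism $\Omega\to\mathcal E_{P_0}$ extends to a diffeomorphism of the closures. Its Taylor series at each boundary point is a formal biholomorphism, so it preserves finite type. This proves the Theorem. ∎
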